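# The unitary branching law from U(p,q) to U(p−1,q) for all representations of Arthur type

Claude

*Autonomous unpublished manuscript*

**Abstract.** H. He determined the discrete spectrum of the restriction of a discrete series representation of $U(p,q)$ to $U(p-1,q)$. We determine the whole direct integral decomposition of this restriction for every weakly fair $A_{\mathfrak q}(\lambda)$, and more generally for every representation of Arthur type. For unitary representations with nonzero cohomology, we also give an elementary rule deciding which terms are nonzero.

## 1. Introduction

### Previous results

Let $\pi$ be an irreducible unitary representation of $U(p,q)$ with $p\ge1$.

For $\pi$ in the discrete series, He [He1] described the discrete spectrum of $\pi|_{U(p-1,q)}$ by an interlacing relation. For tempered $\pi$, the work of Beuzart-Plessis [BP1] and Xue [X] on the local Gan–Gross–Prasad conjecture determines the restriction.

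For non-tempered $\pi$, the explicit results known to us concern special families. These include discretely decomposable restrictions [K] and certain discrete series of symmetric spaces [ØS, KS]. Full branching laws for cohomological representations are known for $O(1,n+1)$ [We]. Recent work on the non-tempered Gan–Gross–Prasad conjecture treats smooth quotients, for general linear groups [CC] and for $p$-adic classical groups [CCW].

### Notation

A *block* $b_i=(c_i;p_i,q_i)$ has centre $c_i\in\frac12\mathbb Z$, signature $(p_i,q_i)$, size $n_i=p_i+q_i$, and *segment*
$$\{c_i+\tfrac{n_i-1}2,\ c_i+\tfrac{n_i-3}2,\ \dots,\ c_i-\tfrac{n_i-1}2\}.$$
Put $\bar b_i=(c_i;q_i,p_i)$.

Let $\mathbb L$ be $\mathbb Z$ or $\mathbb Z+\frac12$. A *list* of type $\mathbb L$ is a sequence $B=(b_1,\dots,b_r)$ with $c_1\ge\dots\ge c_r$ and all segments in $\mathbb L$. Its signature is $\sum(p_i,q_i)$.

Suppose $B$ has signature $(p,q)$ and $\mathbb L=\mathbb Z+\frac{p+q-1}2$. We write $A(B)$ for the representation $A_{\mathfrak q}(\lambda)$ of $U(p,q)$ in which $\mathfrak q=\mathfrak l+\mathfrak u$ has Levi factors $U(p_1,q_1),\dots,U(p_r,q_r)$ in this order, and $\lambda+\rho(\mathfrak u)$ equals $c_i$ on the $i$-th factor. These are all the weakly fair $A_{\mathfrak q}(\lambda)$. The infinitesimal character of $A(B)$ is the union of the segments.

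Blocks of signature $(0,0)$ are ignored. We put $A(B)=0$ if some $p_i$ or $q_i$ is negative.

The symbols $\times$ and $\rtimes$ denote unitary parabolic induction. For a unitary character $\xi$ of $\mathbb C^\times$, put $\xi[m]=\xi\circ\det$ on $GL_m(\mathbb C)$. Let $Z_k$ be the set of $\zeta=\zeta_1\times\dots\times\zeta_k$ with
$$\zeta_i(a)=(a/|a|)^{u_i}|a|^{\sqrt{-1}\,t_i},\qquad u_i\in\mathbb Z,\quad t_1>\dots>t_k>0.$$
Give $Z_k$ the product of counting and Lebesgue measure. The set $Z_0$ is a point.

**The rule.** Let $B$ be a list of type $\mathbb L$, and let $\eta_1>\dots>\eta_s$ lie in $\mathbb L+\frac12$. Merge the $b_i$ and the $\eta_j$ into one decreasing sequence, putting $\eta_j$ before $b_i$ when $\eta_j=c_i$. Number its positions $1,\dots,r+s$. Define a list $B^\eta$ of type $\mathbb L+\frac12$ by the following replacements.

| Entry | Odd position | Even position |
|---|---|---|
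| $(c_i;p_i,q_i)$ | $(c_i;p_i-1,q_i)$ | $(c_i;p_i,q_i-1)$ |
| $\eta_j$ | $(\eta_j;0,1)$ | $(\eta_j;1,0)$ |

Put
$$\mathcal S_N(B)=\bigoplus_{s+2k=N}\ \widehat{\bigoplus_{\eta_1>\dots>\eta_s}}\ \int^\oplus_{Z_k}\zeta\rtimes A(B^\eta)\,d\zeta .$$

### New results

**Theorem A.** *Let $B$ have $r$ blocks of positive size, with all $p_i,q_i\ge0$, and suppose $p\ge1$. Then*
$$A(B)|_{U(p-1,q)}\cong\mathcal S_{r-1}(B).$$
*This decomposition is multiplicity free. Its discrete part is $\widehat\bigoplus_{\eta_1>\dots>\eta_{r-1}}A(B^\eta)$.*

*More generally, let $\pi=\xi_1[m_1]\times\dots\times\xi_l[m_l]\rtimes A(B)$ be a representation of $U(p,q)$, with $\xi_i$ unitary and $m_i\ge1$. Then*
$$\pi|_{U(p-1,q)}\cong\xi_1[m_1-1]\times\dots\times\xi_l[m_l-1]\rtimes\mathcal S_{r+2l-1}(B).$$

By Mœglin and Renard [MR], every member of every Arthur packet of $U(p,q)$ is such a $\pi$. Trapa's algorithm [T] decides which $A(B^\eta)$ vanish.

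The unitary representations with nonzero cohomology are the $A(B)$ with pairwise disjoint segments [VZ]. For these we obtain a closed answer. Call $b_i$ *compact* if $p_iq_i=0$. For a compact block, put $\epsilon_i=1$ if $q_i=0$ and $\epsilon_i=-1$ if $p_i=0$.

**Theorem B.** *Let $B$ be as in the first part of Theorem A, with pairwise disjoint segments.*

1. *$A(B^\eta)\neq0$ if and only if, for every compact block $b_i$,*
$$(-1)^{\#\{j\,:\,\eta_j\ge c_i\}}=(-1)^{i-1}\epsilon_i\qquad\text{and}\qquad |\eta_j-c_i|>\tfrac{n_i-1}2\ \text{ for all } j.$$
2. *Let $v$ be the number of sign changes in the sequence consisting of $+1$ followed by the numbers $(-1)^{i-1}\epsilon_i$ for the compact blocks. The part of $\mathcal S_{r-1}(B)$ indexed by $k$ is nonzero exactly when $r-1-2k\ge v$. In particular, the discrete spectrum is never empty, and the restriction is a Hilbert sum of irreducibles exactly when $v\ge r-2$.*

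Suppose all $n_i=1$. The conditions then say that, in He's notation, $+$ and $\ominus$ occupy the odd positions, while $-$ and $\oplus$ occupy the even ones. This is his interlacing relation, so his theorem is the discrete part of this case.

For a non-tempered example, take $B=((c;1,0),(0;p-2,q),(-c;1,0))$ with $p\ge3$, $q\ge1$ and disjoint segments. The continuous spectrum is $\int^\oplus_{Z_1}\zeta\rtimes\mathbf 1_{U(p-2,q-1)}\,d\zeta$. The discrete spectrum is indexed by the pairs $\eta_1>\eta_2$ lying in the same component of $\mathbb R\setminus\{\pm c\}$.

We also decompose the tensor product of $A(B)$ with a Weil representation (§7) and compute theta lifts of $A(B)$ (Theorem C). Our branching results concern Hilbert space decompositions. We do not determine all smooth quotients of a non-tempered restriction.

### Method

We write $A(B)$ as an iterated theta lift, adding blocks in order of increasing size. Two see-saw identities move the restriction past each lift and shrink its block by one. What remains at the end is a Gelfand–Graev representation.

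Several ideas come from earlier work.

- Lifting by integrals of matrix coefficients is due to Li [L1]. Its relation to degenerate principal series appears in [He2, BMSZ].
- See-saw arguments for this branching problem appear in [He1, X].
- The $K$-type argument in §6 is that of Li [L2] and Cossutta [Co].
- The transfer of Whittaker spectra by theta lifting appears in [GW].
- Inserting an auxiliary principal series, as in §7, is familiar from [GGP].

## 2. Conventions and quoted results

For a Hermitian space $V$ of signature $(p_V,q_V)$, put $\delta_V=p_V-q_V$ and
$$G_V=\{(g,z)\in U(V)\times\mathbb C^\times:z^2=\det g\}.$$
Write $\det^{1/2}=z$, and let $K_V$ be a maximal compact subgroup. A representation has *type* $\kappa+\mathbb Z$ if $(1,-1)$ acts by $(-1)^{2\kappa-\dim V+1}$.

Twisting by $\det^t$ adds $t$ to all centres. This defines $A(B)$, of type $\mathbb L$, for a list of either type, including the empty list. Levi factors $GL_m(\mathbb C)$ are lifted to $G_V$ by $z=\det a/|\det a|$. Put $\chi_c(a)=(a/|a|)^{2c}$. We identify irreducible unitary representations with their Harish-Chandra modules.

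Let $L_\pm$ be the positive and negative lines, and let $\mathbb H=L_+\oplus L_-$. We write $\operatorname{Res}$ for restriction from $G_{V'\oplus L_+}$ to $G_{V'}$. We write $\operatorname{Ind}$ for unitary induction from $G_W$ to $G_{W\oplus L_-}$.

Let $\dim V=m$ and $\dim W=n$. Let $\omega_{V,W}$ be the Weil representation of $G_V\times G_W$ attached to $\operatorname{Hom}(W,V)$. We normalize it so that, for positive definite $V$ and $W$, its Fock space is
$$S(V\otimes W^*)\otimes{\det}_V^{n/2}\otimes{\det}_W^{-m/2}.$$
It takes orthogonal sums in either variable to tensor products, and
$$\omega_{W,V}=\overline{\omega_{V,W}}=\omega_{-V,W}=\omega_{V,-W}.$$
Put $\omega_V^-=\omega_{V,L_-}|_{G_V}$ and $\omega^c_{V,W}=\omega_{V,W}\otimes\det_V^c\otimes\det_W^{-c}$. Superscripts $K$ and $\infty$ denote the Fock space and the Schwartz space.

For a Harish-Chandra module $M$ of $G_W$, define the coinvariant module
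$$\Theta_V^c(M)=\big((\omega^c_{V,W})^K\otimes M\big)_{\mathfrak g_W,K_W}.$$
When lifting from $W$ to $V$, we always assume $d=m-n\ge0$ and that the representation lifted has type $c+\frac{d-1}2+\mathbb Z$. Twisting reduces statements about a fixed $c$ to the case $c=0$.

We use standard properties of cohomological induction [KV] and the following published results.

**(F1)** [V1; M1, Thm 3.3.1; T]. Each $A(B)$ is zero or irreducible and unitary. If it is nonzero and $\zeta\in Z_k$, then $\zeta\rtimes A(B)$ is irreducible. If all blocks have size one, $A(B)$ is tempered.

**(F2)** [VZ, Thm 5.3 and Prop. 6.1]. Suppose the segments of $B$ are disjoint. Then $A(B)$ contains the $K$-type $\Lambda(B)=\lambda+2\rho(\mathfrak u\cap\mathfrak p)$. Its other $K$-types are obtained by adding sums of roots of $\mathfrak u\cap\mathfrak p$. It is the only irreducible unitary representation with its infinitesimal character that contains $\Lambda(B)$.

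Explicitly, $\Lambda(B)$ equals $c_i+h_i$ on the $p_i$ positive coordinates of $b_i$ and $c_i-h_i$ on its $q_i$ negative coordinates, where
$$h_i=\tfrac12\sum_{k<i}(p_k-q_k)-\tfrac12\sum_{k>i}(p_k-q_k).$$

**(F3)** [M1; see also M2]. Suppose $(b_1,\dots,b_j,(c;d,0),b_{j+1},\dots,b_r)$ is a list with disjoint segments. Then
$$\chi_c[d]\rtimes A(B)\cong\bigoplus_{a=0}^dA\big(b_1,\dots,b_j,(c;a,d-a),(c;d-a,a),b_{j+1},\dots,b_r\big),$$
and every summand is nonzero. For $r=0$ this is the decomposition of the unitary degenerate principal series of $U(d,d)$. The general case follows by cohomological induction in the good range, which commutes with parabolic induction on characters.

**(F4)** [Ho; Pr; P, §1.4]. For irreducible $M$, the module $\Theta^c_V(M)$ has finite length. If nonzero, it has a unique maximal submodule, with quotient $\theta^c_V(M)$. Otherwise we put $\theta^c_V(M)=0$. The lift adjoins the segment of $(c;d,0)$ to the infinitesimal character.

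Suppose $c=0$ and $\theta_V(M)\ne0$. Let $\mu_V$ be the weight equal to $\delta_V/2$ on positive coordinates and $-\delta_V/2$ on negative coordinates. Let $\mu$ be a $K$-type of $M$ minimizing $\|\mu-\mu_V\|_1$, and write
$$\mu=\mu_V+(\alpha,0,\beta;\ \gamma,0,\delta),$$
where the strings $\alpha,\gamma$ are positive and $\beta,\delta$ are negative. Then $\#\alpha+\#\delta\le p_V$ and $\#\gamma+\#\beta\le q_V$. Moreover, $\theta_V(M)$ contains $\mu_W+(\alpha,0,\delta;\ \gamma,0,\beta)$.

**(F5)** (A consequence of the conservation relations [SZ, §7].) Suppose $\dim V_1=\dim V_2\le\dim U$. If an irreducible module of $G_U$ is a quotient of both $\omega^K_{U,V_1}$ and $\omega^K_{U,V_2}$, then $V_1\cong V_2$.

**(F6)** (Induction principle [P, Thm 4.5.5].) Let $\tau$ and $\pi=\theta_V^c(\tau)\neq0$ be irreducible and unitary, and let $\zeta\in Z_1$. If $\zeta\rtimes\tau$ and $\zeta\rtimes\pi$ are irreducible, then $\theta^c_{V\oplus\mathbb H}(\zeta\rtimes\tau)=\zeta\rtimes\pi$.

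**(F7)** [LZ]. Let $\ell$ be evaluation at $0$ in the Schrödinger model of $\omega_{\mathbb H^m,V}$ attached to a maximal isotropic subspace of $\mathbb H^m$. Consider the functions $f_\Phi(g)=\ell(g\Phi)$, for all $V$ of dimension $m$ and all Fock vectors $\Phi$. They span the $K$-finite vectors of the representation of $G_{\mathbb H^m}$ unitarily induced from the character $1\boxtimes z^m$ of $GL_m(\mathbb C)\times\{\pm1\}$.

**(F8)** [CHH]. A unitary representation is *tempered* if it is weakly contained in the regular representation. This holds if the coefficients of a dense subspace lie in $L^{2+\epsilon}$ for every $\epsilon>0$. Conversely, $K$-finite vectors in a tempered representation satisfy
$$|(gv,v')|\le(\dim\langle Kv\rangle\dim\langle Kv'\rangle)^{1/2}\,\|v\|\,\|v'\|\,\Xi(g).$$

**(F9)** [HLS, Thm A.5]. Let $\pi_1$ be unitary and $\pi_2$ tempered. Let $u=\sum u_i\otimes v_i\in\pi_1\otimes\pi_2$ be a finite sum. Suppose the $v_i$ are $K$-finite and each $(gu_i,u_j)\Xi(g)$ is integrable. Then $\int(gu,u)\,dg\ge0$.

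**(F10)** (The Whittaker–Plancherel theorem [BP2, §2], with the classification of generic representations [V2; A, Appendix A].) Let $U(V)$ be quasi-split and $\dim V=N$. The representation unitarily induced from a nondegenerate character of a maximal unipotent subgroup is
$$\bigoplus_{s+2k=N}\ \widehat{\bigoplus_{\eta_1>\dots>\eta_s}}\int_{Z_k}^\oplus\zeta\rtimes D_\eta\,d\zeta,\qquad\eta_j\in\mathbb Z+\tfrac{N-1}2 .$$
Here $D_\eta$ is a single discrete series representation with infinitesimal character $\eta$. Its blocks alternate between the signatures $(1,0)$ and $(0,1)$.

## 3. Theta lifting of unitary representations

For $g\in G_V$, let $t_1,\dots,t_m$ be the logarithms of its singular values. Put
$$|g|=\tfrac12\sum_i|t_i|,\qquad\rho(g)=\tfrac14\sum_{i,j}|t_i-t_j|.$$
Then $|g|\le\rho(g)\le(m-1)|g|$. For every $\epsilon>0$, we have $\Xi(g)\ll e^{-\rho(g)+\epsilon|g|}$, and $e^{-2\rho(g)-\epsilon|g|}$ is integrable.

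Let $s_1,\dots,s_n$ be the corresponding numbers for $h\in G_W$. The usual estimate in the Schrödinger model is
$$|(\omega_{V,W}(g,h)\phi,\phi')|\le\mathcal N(\phi)\mathcal N(\phi')e^{-D(g,h)},\qquad D(g,h)=\tfrac12\sum_{i,a}|t_i-s_a|,\tag{1}$$
where $\mathcal N$ is a continuous seminorm on the Schwartz space. The unit Gaussian spans a one-dimensional $K$-type, and its coefficient has absolute value $\prod\cosh(t_i-s_a)^{-1/2}\ge e^{-D(g,h)}$. Note that $D(1,h)=m|h|$.

Call a unitary representation $\tau$ of $G_W$ **$d$-tempered** if $\omega_{X,W}\otimes\tau$ is tempered for every $X$ of dimension $d$. This property passes to direct integrals and to larger $d$.

For $v\in\tau$, put $\|v\|_*=\sum_\mu\dim\mu\,\|v_\mu\|$, where the $v_\mu$ are the $K_W$-isotypic components. Let $\tau^\circ$ be the space on which this norm is finite. It contains all $K_W$-finite vectors and all smooth vectors. If $\tau$ is $d$-tempered, tensoring with the Gaussian and applying (F8) gives
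$$|(\tau(h)v,v')|\le\|v\|_*\|v'\|_*\,\Xi(h)e^{d|h|}.\tag{2}$$

**Lemma 1.** *Let $\tau$ be $d$-tempered and $\dim V=\dim W+d$.*

*(a) The integral*
$$\langle\phi\otimes v,\phi'\otimes v'\rangle=\int_{G_W}(\omega^c_{V,W}(h)\phi,\phi')\,(\tau(h)v,v')\,dh$$
*defines a continuous positive semidefinite form on $(\omega^c_{V,W})^\infty\otimes\tau^\circ$. Its Hausdorff completion $\hat\theta^c_V(\tau)$ is a unitary representation of $G_V$.*

*(b) The representation $\hat\theta^c_V(\tau)$ is $d$-tempered.*

*(c) If $\tau$ is irreducible, then $\hat\theta^c_V(\tau)$ is zero or equals $\theta^c_V(\tau)$.*

*(d) The construction commutes with direct integrals of $d$-tempered representations.*

*Proof.* Take $c=0$.

(a) By (1) and (2), the integrand is bounded by a product of seminorms times $\Xi(h)e^{-n|h|}$. This function is integrable.

Write $V=V_1\oplus X$ with $\dim V_1=n$. Apply (F9) to $\pi_1=\omega_{V_1,W}$ and $\pi_2=\omega_{X,W}\otimes\tau$. This gives positivity on Fock vectors tensored with $K_W$-finite vectors. Continuity of the form gives positivity in general, and also continuity of the $G_V$-action.

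(b) Pad $s$ with $d$ zeros to get $s'\in\mathbb R^m$. Put $N_t(x)=\#\{i:t_i\le x\}$, and define $N_{s'}$ likewise. Then
$$2\sum_{i,a}|t_i-s'_a|-\sum_{i,j}|t_i-t_j|-\sum_{a,b}|s'_a-s'_b|=2\int_{\mathbb R}(N_t-N_{s'})^2dx\ge0 .$$
This says that
$$D(g,h)\ge\rho(g)-d|g|+\rho(h)+d|h|.$$
The triangle inequality also gives
$$D(g,h)\ge m|h|-n|g|\ge-n|g|+\rho(h)+(d+1)|h|.$$
Combining these with weights $1-\epsilon$ and $\epsilon$ yields
$$D(g,h)\ge\rho(g)-(d+2m\epsilon)|g|+\rho(h)+(d+\epsilon)|h|.$$
By (1) and (2), the coefficients of a dense subspace of $\hat\theta_V(\tau)$ are therefore $O(e^{-\rho(g)+(d+\epsilon)|g|})$ for every $\epsilon>0$. Tensoring with $\omega_{X,V}$, where $\dim X=d$, contributes a factor $e^{-d|g|}$. Now apply (F8).

(c) The image of $\omega_{V,W}^K$ tensored with the Harish-Chandra module of $\tau$ is dense in $\hat\theta_V(\tau)$. It is a unitarizable quotient of $\Theta_V(\tau)$, hence semisimple. By (F4), it is zero or $\theta_V(\tau)$.

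(d) Let $\tau=\int^\oplus\tau_x\,dx$. For $K_W$-finite $v$, estimate (2) and Fubini's theorem show that
$$\phi\otimes v\longmapsto\big(x\mapsto\phi\otimes v(x)\big)$$
is an isometry into $\int^\oplus\hat\theta_V(\tau_x)\,dx$. Its image contains a fundamental sequence of sections and is stable under multiplication by bounded measurable functions. Hence the image is dense. ∎

By continuity, we may compute $\hat\theta^c_V(\tau)$ using any dense subspace of the Schwartz space, together with any dense $K_W$-stable space of $K_W$-finite vectors in $\tau$.

**Lemma 2 (see-saw identities).** *Let $d\ge1$ and let $\tau$ be $d$-tempered.*

*(a) If $V=V'\oplus L_+$, then $\operatorname{Res}\hat\theta^c_V(\tau)\cong\hat\theta^c_{V'}(\tau\otimes\omega^-_W)$.*

*(b) If $\operatorname{Ind}\tau$ is $(d-1)$-tempered, then $\hat\theta^c_V(\tau)\otimes\omega_V^-\cong\hat\theta^c_V(\operatorname{Ind}\tau)$.*

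*Proof.* (a) By definition, $\tau\otimes\omega_W^-$ is $(d-1)$-tempered. Since $\omega^c_{V,W}=\omega^c_{V',W}\otimes\omega_W^-$, both sides are completions of the same form.

(b) Put $G=G_{W\oplus L_-}$ and $\Omega=\omega^c_{V,W\oplus L_-}$. For left $K$-finite $f\in C_c^\infty(G)$ and $K_W$-finite $v\in\tau$, put
$$[f,v](x)=\int_{G_W}f(xh)\tau(h)v\,dh.$$
These vectors span a dense $K$-stable space of $K$-finite vectors in $\operatorname{Ind}\tau$. Their coefficients are
$$(g[f,v],[f',v'])=\int_G\int_{G_W}f(g^{-1}xh)\overline{f'(x)}\,(\tau(h)v,v')\,dh\,dx .$$
For $\phi\in\Omega^\infty$, put $\phi_f=\int_Gf(y)\Omega(y^{-1})\phi\,dy$. The substitution $g=xhy^{-1}$ gives
$$\langle\phi\otimes[f,v],\phi'\otimes[f',v']\rangle=\int_{G_W}(\Omega(h)\phi_f,\phi'_{f'})\,(\tau(h)v,v')\,dh .$$
All integrals converge absolutely by (1) and (2), since $x$ and $y$ stay in compact sets.

The vectors $\phi_f$ span a dense subspace of $\Omega^\infty$. On $G_V\times G_W$ we have $\Omega=\omega^c_{V,W}\otimes\omega_V^-$, with $G_W$ acting trivially on the second factor. Thus the completion of the right-hand form is $\hat\theta^c_V(\tau)\otimes\omega_V^-$. ∎

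## 4. Nonvanishing of the integral

For tempered $\tau$, part (a) below is due to Ichino [I], by a different method.

**Proposition 3.** *Let $\tau$ be an irreducible $d$-tempered representation of $G_W$. Put $W'=W\oplus\mathbb H^d$, and let $V$ range over the spaces of dimension $m=n+d$.*

*(a) For every $V$, we have $\hat\theta^c_V(\tau)=\theta_V^c(\tau)$.*

*(b) There is a decomposition into nonzero irreducible summands*
$$\chi_c[d]\rtimes\tau\cong\bigoplus_{V:\ \theta^c_V(\tau)\ne0}\theta^c_{W'}(\theta^c_V(\tau)).$$

*Proof.* Take $c=0$. Put $I=1[d]\rtimes\tau$. It is induced from the stabilizer $P$ of an isotropic $d$-plane $X\subset\mathbb H^d$. Evaluation at $0$ in the mixed model is a map
$$\varepsilon:\omega^\infty_{W',V}\longrightarrow\delta_P^{1/2}\otimes\omega^\infty_{W,V}.$$
It is $P\times G_V$-equivariant, because $\delta_P^{1/2}=|\det_X|_{\mathbb C}^{m/2}$. It maps the Fock space onto the Fock space.

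For smooth vectors $\phi'\in\omega_{W',V}$, $\phi\in\omega_{V,W}$, $v\in\tau$ and $F\in I$, put
$$J_V(\phi',\phi,v,F)=\int_{K_{W'}}\big\langle\phi\otimes v,\ \overline{\varepsilon(k\phi')}\otimes F(k)\big\rangle\,dk .$$
As a function on $G_{W'}$, the integrand transforms under $P$ by $\delta_P$. Hence $J_V$ is $G_{W'}\times G_V$-invariant. It depends on $\phi\otimes v$ only through its image in $\hat\theta_V(\tau)$.

**Claim.** *If $F\neq0$ is $K_{W'}$-finite, then some $J_V(\cdot,\cdot,\cdot,F)$ is nonzero on $K$-finite vectors.*

Apply (F7) to $W'\oplus(-W)\cong\mathbb H^m$ and its maximal isotropic subspace $Y=X\oplus W^\Delta$. The Weil representation is $\omega_{W',V}\otimes\omega_{V,W}$. Up to a nonzero scalar,
$$\ell(\phi'\otimes\phi)=(\phi,\overline{\varepsilon\phi'}),$$
since both functionals are invariant under the Lagrangian subgroup of the Heisenberg group determined by $Y$. Thus $J_V(\phi',\phi,v,F)=J(f_{\phi'\otimes\phi})$, where
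$$J(f)=\int_{K_{W'}}\int_{G_W}f(k,h)\,(\tau(h)v,F(k))\,dh\,dk .$$

The section attached to the Gaussian has constant nonzero absolute value on the maximal compact subgroup. By comparison with it, every continuous section satisfies $|f(k,h)|\ll\|f\|_\infty e^{-m|h|}$, where the supremum is taken over that subgroup. So $J$ is continuous in this norm. If the claim failed, (F7) would force $J$ to vanish on all continuous sections, for every $K_W$-finite $v$.

The $G_{W'}\times G_W$-orbit of $Y$ consists of the maximal isotropic subspaces meeting $-W$ trivially, so it is open. The function
$$(g',h)\longmapsto(F(g'),\tau(h)v)$$
transforms under the stabilizer of $Y$ as a section does. Here we use that $(1,-1)$ acts on $\tau$ by $(-1)^m$. Choose $v$ so that this function is nonzero, and multiply it by a nonnegative compactly supported cutoff on the open orbit. For a suitable cutoff, the resulting section has $J(f)>0$. This proves the claim.

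For each irreducible $\sigma$, the claim gives a conjugate-linear injection
$$\operatorname{Hom}(\sigma,I)\hookrightarrow\bigoplus_V\operatorname{Hom}\big(\Theta_{W'}(\hat\theta_V(\tau)),\sigma\big).$$
The right side has dimension at most one by Lemma 1(c), (F4) and (F5). So $I$ is multiplicity free, and each constituent is $\theta_{W'}(\theta_V(\tau))$ for a unique $V$, which satisfies $\hat\theta_V(\tau)\ne0$.

Conversely, suppose $\theta_V(\tau)\neq0$. Then $\tau$ is a quotient of $\omega^K_{W,V}$. Composing with $\varepsilon$ and applying Frobenius reciprocity gives a nonzero map $\omega^K_{W',V}\to I$. Since $I$ is semisimple, one of its constituents is a quotient of $\omega^K_{W',V}$. By (F5), $V$ is the space attached to that constituent in the previous paragraph. This proves (a) and (b). ∎

## 5. Translation functors

Regard infinitesimal characters as multisets, and multisets as formal sums. Let $S$ be a multiset of $k$ numbers. Let $M$ be a finite length module of $G_V$ with generalized infinitesimal character $\nu$. Define:

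- $T^+_SM$, the component of $M\otimes\Lambda^kV$ with generalized infinitesimal character $\nu-S+(S+1)$;
- $T^-_SM$, the component of $M\otimes\Lambda^kV^*$ with generalized infinitesimal character $\nu-S+(S-1)$.

Here $S\pm1$ denotes the translate of $S$. These are exact functors, defined for all $V$ at once. Note that $(S\pm1)-S$ determines $S$.

**Lemma 4.** *Let $B'$ be obtained from a list $B$ by lowering $c_i,\dots,c_r$ by one. Let $S$ be the union of the lowered segments. Then $T_S^+A(B')=A(B)$. The analogous statement holds for $T_S^-$ when $c_1,\dots,c_i$ are raised.*

*Proof.* This is a standard instance of the translation principle. Filter $\Lambda^kV$ as a $\mathfrak q$-module and use the tensor identity for cohomological induction [KV, Ch. VII]. The graded pieces are $\bigotimes_t\Lambda^{k_t}\mathbb C^{n_t}$ with $\sum k_t=k$. Such a piece raises the largest $k_t$ entries of the $t$-th segment by one. It can contribute to $T_S^+$ only if these entries form $S$.

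The sum of these entries is at least $\sum k_tc'_t$, where the $c'_t$ are the centres of $B'$. The lowered centres are strictly smaller than the others. So this sum exceeds the sum of $S$ unless $k_t=n_t$ for all $t\ge i$. The one remaining piece gives $A(B)$. The other case is symmetric. ∎

**Lemma 5.** *If $c+\frac{d-1}2\notin S$, then $T^+_S\Theta^c_V\cong\Theta^c_VT_S^+$. If $c-\frac{d-1}2\notin S$, then $T^-_S\Theta^c_V\cong\Theta^c_VT_S^-$.*

*Proof.* The Weyl algebra acting on $\omega=(\omega^c_{V,W})^K$ has generators $x_{ia},\partial_{ia}$, spanning $V\otimes W^*$ and $V^*\otimes W$, with $[\partial_{ia},x_{jb}]=\delta_{ij}\delta_{ab}$. The matrix units of $\mathfrak{gl}(V)$ and $\mathfrak{gl}(W)$ act by
$$E_{ij}=\sum_ax_{ia}\partial_{ja}+(\tfrac n2+c)\delta_{ij},\qquad E'_{ab}=-\sum_ix_{ib}\partial_{ia}-(\tfrac m2+c)\delta_{ab}.$$
Define equivariant maps $\alpha:\omega\otimes V\to\omega\otimes W$ and $\beta:\omega\otimes W\to\omega\otimes V$ by
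$$\alpha(\phi\otimes v_i)=\sum_ax_{ia}\phi\otimes w_a,\qquad\beta(\phi\otimes w_a)=\sum_i\partial_{ia}\phi\otimes v_i .$$
Direct calculation gives
$$\beta\alpha=\sum E_{ij}\otimes E_{ji}+\tfrac n2-c,\qquad\alpha\beta=-\sum E'_{ab}\otimes E'_{ba}-\tfrac m2-c.\tag{3}$$

On the tensor product of any $\mathfrak{gl}(V)$-module with $V$, put $C_V=\sum E_{ij}\otimes E_{ji}+\frac{m-1}2$. Define $C_W$ similarly. Let $F_y$ denote the functor taking the generalized $y$-eigenspace of this operator. By Kostant's theorem on tensor products and the formula for the Casimir eigenvalue, $F_y$ is the component in which one entry $y$ of the infinitesimal character becomes $y+1$.

The maps $\alpha,\beta$ induce natural maps between $\Theta^c_V(M)\otimes V$ and $\Theta^c_V(M\otimes W)$. In the $\mathfrak g_W$-coinvariants of $\omega\otimes M\otimes W$ we have
$$\sum E'_{ab}\otimes1\otimes E'_{ba}+\sum1\otimes E'_{ab}\otimes E'_{ba}+n=0 .$$
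With $y_0=c+\frac{d-1}2$, the identities (3) therefore become
$$\beta\alpha=C_V-y_0,\qquad\alpha\beta=\Theta_V^c(C_W)-y_0 .$$
Hence $\alpha$ induces an isomorphism $F_y\Theta^c_V(M)\cong\Theta^c_V(F_yM)$ for every $y\ne y_0$.

Iterate this $k$ times and sum over the distinct orderings of $S$. We obtain an isomorphism between the components of $\Theta_V^c(M)\otimes V^{\otimes k}$ and $\Theta^c_V(M\otimes W^{\otimes k})$ in which the infinitesimal character changes by $(S+1)-S$. It commutes with permutations of the $k$ factors, because the $x_{ia}$ commute. Taking alternating parts proves the first assertion.

The substitution $x\mapsto\partial$, $\partial\mapsto-x$ replaces $V,W,c$ by $V^*,W^*,-c$ in these formulas. This gives the second assertion. ∎

## 6. Theta lifts of $A(B)$

Let $d\ge0$. Let $B$ be a list of type $c+\frac{d-1}2+\mathbb Z$ with nonnegative signatures. Choose $j\in\{0,\dots,r\}$ with $c_j\ge c\ge c_{j+1}$, omitting any undefined inequality. For $a\in\mathbb Z$, put
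$$B_a=(b_1,\dots,b_j,\ (c;a,d-a),\ \bar b_{j+1},\dots,\bar b_r).$$

**Theorem C.** *Suppose every block of $B$ has size at most $\max(d,1)$. Let $\zeta\in Z_k$, and let $\tau=\zeta\rtimes A(B)$ be a representation of $G_W$. Then $\tau$ is $d$-tempered. For every $V$ of dimension $\dim W+d$,*
$$\hat\theta^c_V(\tau)\cong\zeta\rtimes A(B_a),$$
*where $a$ is the integer for which the signature of $B_a$, plus $(k,k)$, is that of $V$. This includes all cases in which $A(B)$ or $A(B_a)$ is zero.*

For blocks of size one, compare Ichino [I], whose proof uses Arthur's multiplicity formula.

*Proof.* We induct on the number $r$ of blocks.

If all blocks have size one, then $\tau$ is tempered. Otherwise, remove a block of maximal size $d'\le d$ and put bars on all later blocks. By induction, $\tau$ is the lift of the resulting representation. It is therefore $d'$-tempered by Lemma 1(b). This proves the first assertion for all lists with $r$ blocks.

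For the second assertion take $c=0$. We assume $k=0$ in Steps 1 and 2. For $0\le a\le d$, let $V_a$ have the signature of $B_a$, and put
$$\pi_a=A(B_a),\qquad\sigma_a=A\big(b_1,\dots,b_j,(0;a,d-a),(0;d-a,a),b_{j+1},\dots,b_r\big).$$

**Step 1: the centres are far from each other and from $0$.**

Suppose $\theta_V(\tau)\neq0$. The entries of $\Lambda(B)-\mu_V$ are positive on $b_1,\dots,b_j$ and negative on the other blocks. Let $e$ be the linear form that sums the former coordinates and subtracts the latter. It is nonnegative on the roots of $\mathfrak u$. By (F2), each $K$-type $\mu$ of $\tau$ satisfies
$$\|\mu-\mu_V\|_1\ge e(\mu-\mu_V)\ge e(\Lambda(B)-\mu_V)=\|\Lambda(B)-\mu_V\|_1 .$$
So (F4) applies to $\Lambda(B)$. Its inequalities say that $V=V_a$ for some $0\le a\le d$.

Let $h_i$ and $h'_i$ be the numbers of (F2) for the old blocks in $B$ and in $B_a$. From their definitions,
$$h'_i-\tfrac{\delta_W}2=\begin{cases}h_i-\delta_V/2,&i\le j,\\-(h_i-\delta_V/2),&i>j.\end{cases}$$
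The number attached to the new block is $\delta_W/2$. Thus the $K$-type supplied by (F4) is $\Lambda(B_a)$.

The representation $\theta_V(\tau)$ has the infinitesimal character of $\pi_a$, and it is unitary by Proposition 3(a). By (F2), it equals $\pi_a$.

By (F3) and Proposition 3(b), exactly $d+1$ spaces $V$ have a nonzero lift. Hence, for some permutation $w$ of $\{0,\dots,d\}$,
$$\theta_{V_a}(\tau)=\pi_a,\qquad\theta_{W'}(\pi_a)=\sigma_{w(a)}\qquad(0\le a\le d).\tag{4}$$

**Step 2: arbitrary centres.**

Repeatedly raise initial strings of $b_1,\dots,b_j$ and lower final strings of $b_{j+1},\dots,b_r$. This produces a list $B^{\rm far}$ to which Step 1 applies. Let $\mathcal T$ be the composite of the functors of Lemma 4 that undo these moves. It takes $\tau^{\rm far},\pi_a^{\rm far},\sigma_a^{\rm far}$ to $\tau,\pi_a,\sigma_a$.

Each factor of $\mathcal T$ satisfies the hypothesis of Lemma 5. Indeed, for $i>j$ the top of the segment of $b_i$ is at most $d/2$. It lies in $\frac{d-1}2+\mathbb Z$, so it is at most $\frac{d-1}2$. After lowering, it is strictly smaller. The case $i\le j$ is symmetric.

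Applying $\mathcal T$ to (4) gives surjections
$$\Theta_{V_a}(\tau)\twoheadrightarrow\pi_a,\qquad\Theta_{W'}(\pi_a)\twoheadrightarrow\sigma_{w(a)}.\tag{5}$$
If $\tau=0$, then all $\pi_a$ vanish, as required. Suppose $\tau\ne0$. By (5), $\theta_{V_a}(\tau)=\pi_a$ whenever $\pi_a\neq0$. It remains to show that all other lifts vanish.

Exterior powers of $W$ and $W^*$ are $P$-subquotients of those of $W'$ and $W'^*$. Therefore $1[d]\rtimes\tau$ is a subquotient of
$$\mathcal T(1[d]\rtimes\tau^{\rm far})=\bigoplus_a\sigma_a .\tag{6}$$
Suppose $\theta_V(\tau)\neq0$. By Proposition 3(b) and (6), $\theta_{W'}(\theta_V(\tau))$ is a nonzero $\sigma_{w(a)}$. By (5), $\pi_a\neq0$, and $\sigma_{w(a)}$ is also a quotient of $\omega^K_{W',V_a}$. Now (F5) gives $V=V_a$. With Proposition 3(a), this settles $k=0$.

**Step 3: arbitrary $k$.**

We may assume $A(B)\ne0$. By (F1) and (F6),
$$\theta_{V_a\oplus\mathbb H^k}(\tau)=\zeta\rtimes\pi_a\quad\text{whenever }\pi_a\neq0.$$
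We also have $1[d]\rtimes\tau\cong\zeta\rtimes(1[d]\rtimes A(B))$. By (6) and (F1), this has the same length as $1[d]\rtimes A(B)$. Proposition 3(b) then shows that $\tau$ and $A(B)$ have equally many nonzero lifts. So $\tau$ has no further nonzero lifts, and Proposition 3(a) completes the proof. ∎

## 7. Proof of Theorem A

**Lemma 6.** *For any unitary representation $\tau$ of $G_W$, any unitary character $\xi$, and any $m\ge1$,*
$$\operatorname{Res}(\xi[m]\rtimes\tau)\cong\xi[m-1]\rtimes\operatorname{Ind}\tau .$$

*Proof.* Write $W\oplus\mathbb H^m=V'\oplus\mathbb Ce$ with $(e,e)=1$. By Witt's theorem, the isotropic $m$-planes not contained in $V'$ form a single $U(V')$-orbit. This orbit is open and has null complement.

Write such a plane as $X=X'\oplus\mathbb C(e+f)$, where $X'=X\cap V'$ and $f\in V'$ is orthogonal to $X'$ with $(f,f)=-1$. Its stabilizer consists of the elements that preserve $X'$ and fix $f$ modulo $X'$. Thus the stabilizer is
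$$(GL(X')\times G_W)\ltimes N'\ \subset\ (GL(X')\times G_{W\oplus\mathbb Cf})\ltimes N',$$
where the larger group is the parabolic subgroup stabilizing $X'$. The inducing representation restricts to $\xi[m-1]\boxtimes\tau$, with $N'$ acting trivially. Mackey's restriction theorem and induction in stages give the result. ∎

It follows that
$$\operatorname{Res}(\xi[m]\rtimes\tau)\cong\xi[m-1]\rtimes\operatorname{Res}(\xi'\rtimes\tau)$$
for every unitary character $\xi'$ of $\mathbb C^\times$. The order of the factors in a unitary parabolic induction is immaterial. Hence the decompositions in Theorem A follow from (7) below.

**Proposition 7.** *Let $B$ be a list of either type with $r$ blocks of positive size and nonnegative signature. Let $\zeta^0\in Z_l$, and let $\pi=\zeta^0\rtimes A(B)$ be a representation of $G_V$, possibly zero. Then*
$$\operatorname{Res}\pi\cong\mathcal S_{r+2l-1}(B)\qquad\text{if }p_V\ge1,\tag{7}$$
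$$\pi\otimes\omega_V^-\cong\mathcal S_{r+2l}(B).\tag{8}$$

*Proof.* We first check signatures. In passing from $B$ to $B^\eta$, the total size changes by $s-r$. The entry in position $t$ changes $\sum(p_i-q_i)$ by $(-1)^t$. Consequently, the signature of $B^\eta$ plus $(k,k)$ is $(p_V-1,q_V)$ in (7), and $(p_V,q_V)$ in (8).

We prove both formulas, for all $l$, by induction on $r$.

**The case $r=0$.** If $l=0$, only (8) applies, and it is immediate. Suppose $l\ge1$. Then $\pi$ is induced from the unitary principal series $\zeta^0$ of $GL(X)$, where $X$ is maximal isotropic in $V=\mathbb H^l$.

A *mirabolic* subgroup of $GL(X)$ is the stabilizer of a nonzero linear form. By the Kirillov model [JS, §3], the restriction of $\zeta^0$ to it is induced from a nondegenerate character of a maximal unipotent subgroup.

For (7), the stabilizer in Lemma 6 maps onto the mirabolic subgroup fixing $(\cdot,e)|_X$. The preimage of a maximal unipotent subgroup is maximal unipotent in $U(l-1,l)$, and the character pulls back to a nondegenerate one. Thus (F10) applies, after a determinant twist if necessary. For this signature, the only alternating pattern begins with $(0,1)$. This proves (7).

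For (8), realize $\omega_V^-$ on $L^2(X^*)$. The Siegel unipotent radical $N_X$ is the space of Hermitian forms $b$ on $X^*$. It acts at $y\in X^*$ by a character $b\mapsto\psi(b(y,y))$. The group $GL(X)$ is transitive on $X^*\setminus\{0\}$.

So, on the Siegel parabolic subgroup, $\omega_V^-$ is induced from a character of $M_yN_X$, where $M_y$ is the mirabolic subgroup fixing $y$. The tensor identity and the Kirillov model show that $\pi\otimes\omega_V^-$ is induced from a nondegenerate character of a maximal unipotent subgroup. Again (F10) applies.

We must show that each nonempty pattern $D_\eta$ begins with $(0,1)$. Suppose one begins with $(1,0)$, and take $c=\eta_1-\frac12$. By Theorem C with $d=0$, every $\zeta\rtimes D_\eta$ has a nonzero lift to signature $(l+1,l-1)$. By Lemmas 1(d) and 2(a), $\pi$ then has a nonzero lift to signature $(l+2,l-1)$. This contradicts Theorem C with $d=1$, which allows only $(l+1,l)$ and $(l,l+1)$. This proves (8).

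**The inductive step.** Choose a block $b_i$ of maximal size $d\ge1$. Put
$$c=c_i,\qquad C=(b_1,\dots,b_{i-1},\bar b_{i+1},\dots,\bar b_r),\qquad\tau=\zeta^0\rtimes A(C).$$
By Theorem C, $\pi=\hat\theta^c_V(\tau)$. The inductive hypothesis gives
$$\tau\otimes\omega_W^-\cong\mathcal S_{r+2l-1}(C).$$
Choose $\xi$ with $\xi\times\zeta^0\in Z_{l+1}$. Lemma 6 and the inductive hypothesis give
$$\operatorname{Ind}\tau\cong\operatorname{Res}(\xi\rtimes\tau)\cong\mathcal S_{r+2l}(C).$$
Every block of $C^\eta$ has size at most $\max(d-1,1)$. By Theorem C, both of these representations are therefore $(d-1)$-tempered. Lemma 2 yields
$$\operatorname{Res}\pi\cong\hat\theta^c_{V'}\big(\mathcal S_{r+2l-1}(C)\big),\qquad\pi\otimes\omega^-_V\cong\hat\theta^c_V\big(\mathcal S_{r+2l}(C)\big).$$
By Lemma 1(d), it remains to show that in each case $\zeta\rtimes A(C^\eta)$ lifts to $\zeta\rtimes A(B^\eta)$.

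Insert $b_i$ at its place in the merged sequence. The earlier entries keep their positions, while every later position changes parity. By the rule in §1, $B^\eta$ is therefore obtained from $C^\eta$ by inserting a block of centre $c$ and size $d-1$, and putting bars on all later blocks.

If $C^\eta$ has a negative signature entry, so does $B^\eta$, and both representations vanish. Otherwise Theorem C applies, with $d-1$ in place of $d$. The signature check at the start of the proof shows that the lift is exactly $\zeta\rtimes A(B^\eta)$. ∎

Finally, the nonzero representations $\zeta\rtimes A(B^\eta)$ are irreducible by (F1). Their infinitesimal characters determine $(k,\eta,\zeta)$. Hence $\mathcal S_N(B)$ is multiplicity free. The measure on $Z_k$ has no atoms for $k>0$, so the discrete part is the part with $k=0$. This completes the proof of Theorem A. ∎

## 8. Proof of Theorem B

Let
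$$J_i=\{y\in\mathbb L+\tfrac12:\ |y-c_i|<\tfrac{n_i-1}2\}.$$
This is the segment of the shortened block coming from $b_i$. The position of $b_i$ in the merged sequence is $i+\#\{j:\eta_j\ge c_i\}$. Thus the first condition in part 1 says exactly that $B^\eta$ has no negative signature entry. The second says that no $\eta_j$ lies in $J_i$ for a compact block $b_i$.

**Necessity.** Assume the first condition, and suppose $J_i$ contains some $\eta_j$ for a compact $b_i$. Then one such $\eta_j$ is adjacent to $b_i$ in the merged sequence. Their positions have opposite parity, so the two resulting blocks are definite of the same sign.

Use induction in stages to induce these two blocks first. We obtain a module of a compact unitary group with singular infinitesimal character, which must be zero. Hence $A(B^\eta)=0$.

**Sufficiency.** Assume both conditions. For each noncompact $b_i$, group its shortened block with the $\eta_j$ lying in $J_i$. This gives a consecutive sublist $E_i$ of $B^\eta$. Let each remaining block form a group by itself.

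The infinitesimal characters of the groups lie in disjoint, decreasing intervals. So $A(B^\eta)$ is cohomologically induced in the good range from the product of the modules attached to the groups. Induction in the good range preserves nonvanishing [V1]. It therefore suffices to prove $A(E_i)\ne0$.

Reversing all signatures if necessary, we may assume that $E_i$ begins in an even position. Apply the rule of §1 to $E_i$ with the empty sequence $\eta$. All positions now have the opposite parity. Each block coming from an $\eta_j$ disappears, and the remaining block becomes $(c_i;p_i-1,q_i-1)$. Thus $A(E_i^{\varnothing})$ is a character, and in particular is nonzero.

This character contributes to the right side of (7) for $A(E_i)$ when $E_i$ has an odd number of blocks. It contributes to the right side of (8) when that number is even. In either case $A(E_i)\neq0$. This proves part 1.

**Part 2.** Each sign change requires at least one $\eta_j$, so the conditions force $s\ge v$. Conversely, suppose $s\ge v$. Place one $\eta_j$ at $c_i+n_i/2$ for each compact block at which the sign changes, and place the other $s-v$ below all the segments. Both conditions then hold.

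Since $s=r-1-2k$, the part indexed by $k$ is nonzero exactly when $r-1-2k\ge v$. The restriction is nonzero, so this inequality holds for some $k$, and hence for $k=0$. It fails for every $k\ge1$ exactly when $v\ge r-2$. ∎
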